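# Double-exponential bounds for critically bounded Navier–Stokes solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve the Navier–Stokes equations in $\mathbb R^d$ with $\|u\|_{L^\infty_tL^d_x}\le A$. We prove that $t^{1/2}\|u(t)\|_\infty$ is at most $\exp\exp(A^C)$ if $d=3$, and at most $\exp\exp(A^{C\log A})$ if $d\ge4$. The previous bounds were triple exponential (Tao) and quadruple exponential (Palasek), respectively. Our estimate needs only a weak-$L^d$ bound in time, together with the $L^d$ norm at the final time.

## 1. Results

We consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^d,\quad d\ge3 .$$

### Previous work

Escauriaza, Seregin and Šverák [ESS] proved that Leray–Hopf solutions in $L^\infty_tL^3_x$ are smooth when $d=3$. Dong and Du [DD] proved this for $L^\infty_tL^d_x$ in every dimension, and showed that global solutions in this class tend to zero.

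Later qualitative extensions cover Lorentz spaces (Phuc), Besov spaces (Gallagher–Koch–Planchon, Albritton, and Li–Wang for $d\ge4$), and boundaries (Dong–Wang for $d\ge4$). For $d=3$, Seregin showed that the $L^3$ norm tends to infinity at a blow-up time.

The best quantitative results I know are the following. I quote the literature from memory.

* For $d=3$, Tao [T] proved $t^{1/2}\|u(t)\|_\infty\le\exp\exp\exp(A^C)$. This gives the blow-up rate $(\log\log\log\frac1{T_*-t})^c$ for the $L^3$ norm along a sequence of times.
* For $d\ge4$, Palasek [P2] proved the corresponding results with four exponentials and four logarithms.
* For axisymmetric solutions in $d=3$, Palasek [P1] obtained two exponentials.
* For $d=3$ and a blow-up with $\|u\|_{L^\infty_tL^{3,\infty}_x}\le A$, Barker and Prange [BP] proved a spatially localized form of $\|u(t)\|_3^3\ge\log\frac1{T_*-t}\big/\exp\exp(A^C)$.

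### New results

Call a solution *classical* on a compact time interval if it is smooth, $u$ and all its derivatives are bounded, and $p=R_iR_j(u_iu_j)$. Let $\|f\|_{d,q}$ be the Lorentz quasinorm, that is, the $L^q(dh/h)$ norm of $h\,|\{|f|>h\}|^{1/d}$. Then $\|f\|_{d,\infty}\le\|f\|_d$ and $d\,\|f\|_{d,d}^d=\|f\|_d^d$.

For $A\ge3$ put
$$\Phi=\Phi(A)=\begin{cases}A,&d=3,\\ A^{\log A},&d\ge4.\end{cases}$$
Constants $C,c>0$ depend only on $d$ unless stated otherwise.

**Theorem A.** *Let $u$ be classical on $[0,T]$ with $\sup_t\|u(t)\|_{d,\infty}\le A$. Then, with $E=\exp(\Phi^C)$,*
$$h\,\big|\{|u(T)|>h\}\big|^{1/d}\ge E^{-1}\qquad\text{whenever}\quad T^{-1/2}\le h\le E^{-1}\|u(T)\|_\infty. \tag{1.1}$$
*Consequently, for $1\le q<\infty$,*
$$\|u(T)\|_\infty\le E\,T^{-1/2}\exp\big((E\|u(T)\|_{d,q})^q\big). \tag{1.2}$$

**Theorem B.** *Let $u$ be a Leray–Hopf solution on $(0,T)$, $T\le\infty$, with $\|u\|_{L^\infty_tL^d_x}\le A$. Then $u$ is smooth and unique, and*
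$$\|u(t)\|_\infty\le\exp\exp(\Phi^C)\,t^{-1/2}\qquad(0<t<T).$$

**Corollary C.** *Suppose the mild solution with data in $L^d$ has maximal existence time $T_*<\infty$. Then*
$$\limsup_{t\uparrow T_*}\frac{\|u(t)\|_3}{(\log\log\frac1{T_*-t})^c}=\infty\qquad(d=3),$$
$$\limsup_{t\uparrow T_*}\frac{\|u(t)\|_d}{\exp\Big(c\sqrt{\log\log\log\frac1{T_*-t}}\Big)}=\infty\qquad(d\ge4).$$
*If also $\sup_t\|u(t)\|_{d,\infty}\le A$, then $\|u(t)\|_d^d\ge\exp(-\Phi^C)\log\frac1{T_*-t}$ for all $t$ near $T_*$.*

Thus one exponential is removed from Tao's theorem, with no symmetry assumption. For $d\ge4$, the quadruple logarithm is replaced by a rate that exceeds every power of the triple logarithm. I do not claim improvements of the Besov or boundary results, or of Seregin's theorem.

### Method and credit

The overall scheme is Tao's: carry concentration to the final time by Carleman estimates, then sum over scales. In [T], one exponential is spent on finding a regular annulus around the concentration point. There are two new steps here.

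1. We move to an *extreme point* of the concentration set. A whole half-space next to it is regular, and a quantitative form of the half-space theorem of [ESS] applies. We lose track of location, so we sum over level sets instead of annuli.
2. For $d\ge4$, where Leray's epochs of regularity are unavailable, a halving argument finds a chain of only $O(\log^2A)$ regular balls leading to a point with substantial vorticity.

Using the critical bound to make the local energy estimate quadratic, and the point-picking in Lemma 3, come from [DD]. Propagating through spatial regions of regularity in high dimensions is an idea of [P2]. The use of the Appell transform in unique continuation is familiar from work of Escauriaza, Kenig, Ponce and Vega.

## 2. Notation and standard facts

Balls $B(x,r)$ are closed, and $Q(x,t,r)=B(x,r)\times[t-r^2,t]$. We write $B_r,Q_r$ when the centre is the origin, and $H=\partial_t-\Delta$. Since $A\ge3$, constants can be absorbed into powers of $A$.

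Until the end of Section 6, $u$ is classical on $[-4,1]$ and $\sup_t\|u(t)\|_{d,\infty}\le A$. Scale-invariant statements hold on any time interval and are proved at unit scale. We have
$$\|u(t)\|_{L^k(B(x,r))}\le C_kAr^{d/k-1}\quad(1\le k<d),\qquad \int_{|u|>h}|u|^2\,dx\le CA^dh^{2-d}. \tag{2.1}$$
The vorticity $\omega_{ij}=\partial_iu_j-\partial_ju_i$ satisfies
$$H\omega_{ij}=\partial_j(u_k\omega_{ki})-\partial_i(u_k\omega_{kj}),\qquad\Delta u_j=\partial_i\omega_{ij}. \tag{2.2}$$
In particular, $|H\omega|\le C(|u||\nabla\omega|+|\nabla u||\omega|)$.

Define the scale-invariant quantities
$$m(x,t,r)=r^3\int_{\mathbb R^d}\frac{|u(y,t)|^2\,dy}{(r+|x-y|)^{d+1}},\qquad Y(x,t,r)=\frac1{r^2}\int_{t-r^2}^tm(x,s,r)\,ds .$$
By (2.1), $m,Y\le CA^2$. If $|x-x'|\le10r$ and $r'\le r$, comparing the weights gives
$$m(x',t,r')\le C(r/r')^{d-2}m(x,t,r),\qquad Y(x',t',r')\le C(r/r')^dY(x,t,r), \tag{2.3}$$
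where the second inequality requires $[t'-r'^2,t']\subset[t-r^2,t]$.

We use two elementary interpolation inequalities. On a ball of radius between $1/2$ and $1$,
$$\|\nabla g\|_\infty^2\le C\|g\|_\infty\|g\|_{C^2}. \tag{2.4}$$
Next, let $K\ge2$ and suppose $|g|+|\nabla_{x,t}g|\le K$ on $B\times J$, where $B$ has radius at least $1$ and $|J|\ge1/K$. Integrating near a maximum point gives
$$\sup_{B\times J}|g|\le K^C\|g\|_{L^2(B\times J)}^{2/(d+3)}. \tag{2.5}$$

**Lemma 1 (Serrin's interior estimate).** *If $|u|\le2/r$ on $Q(x,t,r)$, then $|\nabla^ku|\le C_kr^{-1-k}$ on $Q(x,t,r/2)$ for all $k\ge0$.*

*Proof.* We recall the standard argument, at unit scale. The function $H\omega$ is a combination of second derivatives of $u\otimes u$. By maximal regularity, the Duhamel term generated by $1_{Q_1}u\otimes u$ is bounded in every $L^k$, $1<k<\infty$. Its difference from $\omega$ is caloric in $Q_1$ and bounded in a negative Sobolev norm, hence bounded on smaller cylinders.

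So $\omega$ is locally bounded in every such $L^k$. The first equation in (2.2) now gives a Hölder bound for $\omega$, and the second gives an $L^\infty_tC^{1,\alpha}_x$ bound for $u$. Alternating the two equations gives all spatial derivatives. ∎

## 3. Regularity with polynomial thresholds

**Lemma 2.** *There is $\tau_1=A^{-C}$ such that:*

(a) $r^{2-d}\iint_{Q(x,t,r/2)}|\nabla u|^2\le A^CY(x,t,r)$;

(b) $m(x,t',r)\le Cm(x,t,r)$ *for* $t\le t'\le t+\tau_1r^2$.

*Proof.* Take $x=0$, $r=1$, and write $m(s)=m(0,s,1)$. For $\frac12\le a<b\le1$, let $\zeta$ be a standard cutoff equal to $1$ on $B_a$ and supported in $B_{(a+b)/2}$. Let $q=\frac{d-1}{d-2}$. This exponent is conjugate to $d-1$, and $2<2q<\frac{2d}{d-2}$.

Write $p=p_1+p_2$ with $p_1=R_iR_j(1_{B_b}u_iu_j)$. Then
$$\|p_1\|_q\le C\|u\|^2_{L^{2q}(B_b)},\qquad|\nabla p_2|\le C(b-a)^{-d-1}m\quad\text{on }B_{(a+b)/2}.$$
The local energy identity and $\|u\|_{L^{d-1}(B_1)}\le CA$ give
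$$\begin{aligned}\frac d{ds}\int|u|^2\zeta+2\int|\nabla u|^2\zeta&=\int|u|^2\Delta\zeta+\int\big(|u|^2+2p-2p_2(0,s)\big)u\cdot\nabla\zeta\\&\le CA(b-a)^{-d-2}\big(m+\|u\|_{L^{2q}(B_b)}^2\big)\\&\le\frac12\int_{B_b}|\nabla u|^2+\Big(\frac A{b-a}\Big)^Cm .\end{aligned} \tag{3.1}$$
The last step uses the Gagliardo–Nirenberg and Young inequalities.

Recall the standard iteration lemma. If $F\ge0$ is bounded and $F(a)\le\frac12F(b)+P(b-a)^{-\alpha}+P'$ for all such $a,b$, then $F(\frac12)\le C_\alpha(P+P')$.

For (a), take $t=0$. Multiply (3.1) by a time cutoff that vanishes at $-b^2$ and equals $1$ on $[-a^2,0]$. Integrate, and apply the iteration lemma to $F(a)=\iint_{Q_a}|\nabla u|^2$.

For (b), integrate (3.1) over $[t,t']$ and use $F(a)=\int_{B_a}|u(t')|^2+\int_t^{t'}\!\int_{B_a}|\nabla u|^2$. After rescaling, the result is
$$R^{2-d}\int_{B_R}|u(t')|^2\le CR^{2-d}\int_{B_{2R}}|u(t)|^2+A^CR^{-2}\int_t^{t'}m(0,s,2R)\,ds .$$
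For $R\ge1$ we have $m(0,s,2R)\le8R^3m(s)$. Also, $m$ is comparable to $\sum_{R=1,2,4,\dots}R^{-d-1}\int_{B_R}|u|^2$. Multiplying by $R^{-3}$ and summing gives
$$m(t')\le Cm(t)+A^C\int_t^{t'}m(s)\,ds.$$
Gronwall's inequality finishes the proof. ∎

It is essential that the constants in the conclusions of the next lemma do not depend on $A$.

**Lemma 3.** *There are $\varepsilon=A^{-C}$ and $C_*=C_*(d)\ge1$ such that $Y(x,t,r)\le\varepsilon$ implies:*

(a) $Y(x',t',r')\le C_*Y(x,t,r)$ *for* $(x',t')\in Q(x,t,r/2)$ *and* $r'\le r/2$;

(b) $|\nabla^ku|\le C_kr^{-1-k}$ *on* $Q(x,t,r/8)$ *for all* $k\ge0$.

*Proof.* Take $(x,t,r)=(0,0,1)$ and write $Y=Y(0,0,1)$. Let $u_\ell$ be a spatial mollification of $u$ at scale $\ell\le1/4$. Then $Hu_\ell=k_\ell*(u\otimes u)$ with $|k_\ell(x)|\le C(\ell+|x|)^{-d-1}$. Hence $|Hu_\ell(\cdot,s)|\le C\ell^{-d-1}m(0,s,1)$ on $B_1$.

The Duhamel integral of $1_{Q_{1/2}}Hu_\ell$ is therefore bounded by $C\ell^{-d-1}Y$. Subtracting it and using the interior estimate for caloric functions, we get
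$$\sup_{Q_{1/4}}|u_\ell|\le CY^{1/2}+C\ell^{-d-1}Y. \tag{3.2}$$
By Lemma 2(a), $\iint_{Q_{1/4}}|u-u_\ell|^2\le\ell^2A^{C'}Y$ for some $C'=C'(d)$.

Let $\vartheta\le1/4$ be dyadic. Define $\ell$ by $\ell^2A^{C'}=\vartheta^{d+2}$, and suppose $Y\le\ell^{2d+2}$. The last two estimates give $\iint_{Q_R}|u|^2\le CR^{d+2}Y$ for $\vartheta\le R\le1/4$. Summing over dyadic $R$,
$$Y(0,0,\vartheta)\le C\vartheta\Big(Y+\sum_{\vartheta\le R\le1/4}R^{-d-1}\iint_{Q_R}|u|^2\Big)\le C\vartheta Y,$$
with $C$ independent of $\vartheta$ and $A$.

Fix $\vartheta$ with $C\vartheta\le1$. By iteration, $Y(0,0,\vartheta^n)\le Y$ for all $n$. Using (2.3) to move the centre and to reach intermediate radii, we obtain (a) for any $\varepsilon\le c\ell^{2d+2}$.

For (b), let $\varrho(x,t)=\frac12-\max(|x|,|t|^{1/2})$, and let $z$ maximize $\varrho|u|$ on $Q_{1/2}$. Put $N=|u(z)|$ and suppose $\varrho(z)N>2$. On $Q(z,1/N)$ we then have $\varrho\ge\varrho(z)/2$, so $|u|\le2N$ there.

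Rescale this cylinder to $Q_1$. The rescaled solution has $|u(0,0)|=1$. It has $Y\le C_*\varepsilon$ by (a), and $|\nabla u|\le C$ on $Q_{1/2}$ by Lemma 1. Thus (3.2) gives
$$1\le C\ell+C\varepsilon^{1/2}+C\ell^{-d-1}\varepsilon\qquad\text{for every }\ell\le1/4.$$
This is false once $\varepsilon$ is below a dimensional constant. Hence $\varrho|u|\le2$, so $|u|\le8$ on $Q_{1/4}$. Lemma 1 gives (b). ∎

Call $(x,t,r)$ **bad** if $Y(x,t,r)>\varepsilon$.

**Lemma 4.** *There is an integer $2\le M\le A^C$ with the following property. For $t\in[0,1]$ and $r\le1$, every $r$-separated subset of*
$$\{x:\ (x,t',r')\text{ is bad for some }t'\in[t-r^2,t],\ r'\le r\}$$
*has at most $M$ points. In particular, $M$ balls of radius $r$ cover this set.*

*Proof.* By Lemma 3(a), each point of the set satisfies $Y(x,t,2r)>\varepsilon/C_*$. Rescale so that $2r=1$. For $n$ separated points $\xi_i$ we have $\sum_i(1+|y-\xi_i|)^{-d-1}\le C$. Splitting $|u|$ at height $h$ and using (2.1),
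$$n\varepsilon/C_*\le Cnh^2+CA^dh^{2-d}.$$
Taking $h=c\varepsilon^{1/2}$ gives $n\le CA^d\varepsilon^{-d/2}$. ∎

**Lemma 5.** *Let $0<\eta<1$ and $\sigma=c(\eta/A^2)^4$. If $m(x,s,r)\ge\eta$, there is $y$ with*
$$\sigma r\le|y-x|\le r/\sigma,\qquad|\omega(y,s)|\ge\sigma r^{-2}.$$

*Proof.* Take $x=0$, $r=1$, and suppose there is no such $y$. Put $N=\sigma^{-1/2}$. Let $\chi$ be a standard cutoff equal to $1$ on $\{2\sigma\le|y|\le N\}$ and supported in $\{\sigma\le|y|\le2N\}$. Recovering $\chi u$ from its curl and divergence gives
$$|\chi u|\le C|\cdot|^{1-d}*\big(\chi|\omega|+|\nabla\chi||u|\big).$$
For $\sigma^{1/4}\le|y|\le N/2$, it follows from (2.1) that
$$|u(y)|\le C\big(\sigma N+A/N+A\sigma^{d-2}|y|^{1-d}\big)\le CA\sigma^{1/2}.$$
Using (2.1) on the two remaining regions,
$$m(0,s,1)\le CA^2\big(\sigma+\sigma^{(d-2)/4}+N^{-3}\big)\le CA^2\sigma^{1/4}<\eta,$$
a contradiction. ∎

Part (a) of the next lemma is a form of Leray's epochs of regularity. Part (b) is our substitute in higher dimensions: at most times, a bad point is accompanied by concentration at a prescribed larger scale.

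**Lemma 6.**

(a) *Let $d=3$, $R\ge1$ and $\rho\le1$. The set of $s\in[0,1]$ for which $(x,s,\rho)$ is bad for some $x\in B_R$ has measure at most $\rho(AR)^C$.*

(b) *Let $d\ge3$, $0<\gamma<1$ and $\eta=(\gamma/A)^C$. Let $r\le1$ and $\rho\le\eta r$. For all $s\in[0,1]$ outside a set of measure at most $\gamma$, every bad $(x,s,\rho)$ satisfies $m(x,s,r)\ge\eta$.*

*Proof.* (a) Let $g(t)=\|u(t)\|^2_{L^6(B_{R+1})}+A^2$. Hölder's inequality on $B(x,1)$ and (2.1) outside it give $m(x,t,\rho)\le C\rho g(t)$ for $x\in B_R$. Sobolev's inequality and Lemma 2(a) give $\int_{-1}^1g\le(AR)^C$. Thus
$$\int_0^1\sup_{x\in B_R}Y(x,s,\rho)\,ds\le\rho(AR)^C,$$
and Chebyshev's inequality applies.

(b) Define $h$ by $h^2=\gamma\tau_1/(2M)$. Choose the exponent in $\eta$ so that $\eta\le\min(h/2,\,c\varepsilon h^{d-2})$. Call $(x,s)$ *exceptional* if $(x,s,\rho)$ is bad and $m(x,s,r)<\eta$.

Cover $[0,1]$ by at most $2/(\tau_1r^2)$ subintervals $J$ of length at most $\tau_1r^2$. By Lemma 4, the exceptional pairs with $s\in J$ have their spatial points in $M$ balls of radius $r$.

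Suppose two such pairs $(x,s)$ and $(x',s')$ belong to the same ball, with $s'\ge s+h^2r^2$. Lemma 2(b) gives $m(x,\cdot,r)\le C\eta$ on $[s,s']$. By (2.3),
$$Y(x',s',hr)\le Ch^{2-d}\eta\le\varepsilon/C_*.$$
Lemma 3(a) then says that $(x',s',\rho)$ is not bad, a contradiction.

So the exceptional times for one ball and one $J$ lie in an interval of length $h^2r^2$. Their total measure is at most $2Mh^2/\tau_1=\gamma$. ∎

## 4. Two Carleman lemmas

Functions in this section may be vector valued. For a real weight $\phi$, set
$$v=e^\phi g,\qquad V=\phi_t+|\nabla\phi|^2,\qquad S=-\Delta-V.$$
Then $e^\phi Hg=Sv+(\partial_t+2\nabla\phi\cdot\nabla+\Delta\phi)v$. Expand the square, discard the square of the second term, and integrate the cross term by parts. For $v$ decaying rapidly in space, this gives
$$\begin{aligned}\int e^{2\phi}|Hg|^2\ge{}&\int|Sv|^2+\frac d{dt}\int\big(|\nabla v|^2-V|v|^2\big)\\&+\int4D^2\phi(\nabla v,\nabla v)+\int\big(V_t+2\nabla\phi\cdot\nabla V-\Delta^2\phi\big)|v|^2 .\end{aligned} \tag{4.1}$$

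The first lemma is a classical three-cylinder inequality, with the dependence on the coefficients made explicit.

**Lemma 7.** *There is $\theta=\theta(d)\in(0,1)$ with the following property. Let $K\ge2$ and $1/K\le\tau\le1$. Suppose $w$ is smooth on $B_7\times[-\tau,\tau]$ and*
$$|Hw|\le K(|w|+|\nabla w|),\qquad|w|+|\nabla w|+|\nabla^2w|+|w_t|\le K.$$
*If $\Lambda\ge K^C$ and $|w|\le e^{-\Lambda}$ on $B_1\times[-\tau,\tau]$, then $|w|\le e^{-\theta\Lambda}$ on $B_3\times[-\tau/2,\tau/2]$.*

*Proof.* Let $\phi=\lambda/|x|$, and let $g$ be compactly supported in $\{\frac12<|x|<7\}\times\mathbb R$. Here $V=\lambda^2|x|^{-4}$. The Hessian of $\phi$ has radial eigenvalue $2\lambda|x|^{-3}$ and tangential eigenvalue $-\lambda|x|^{-3}$. So the second line of (4.1) is at least
$$\lambda\int|x|^{-3}\big(-4|\nabla v|^2+8V|v|^2\big)-C\lambda\int|v|^2.$$
Also, for $\lambda\ge1$,
$$\int|Sv|^2\ge6\lambda\int|x|^{-3}v\cdot Sv-C\lambda^2\int|v|^2\ge6\lambda\int|x|^{-3}\big(|\nabla v|^2-V|v|^2\big)-C\lambda^2\int|v|^2 .$$
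Adding these and integrating in time gives, for $\lambda\ge C$,
$$\iint e^{2\phi}\big(\lambda^3|g|^2+\lambda|\nabla g|^2\big)\le C\iint e^{2\phi}|Hg|^2. \tag{4.2}$$

Fix a smooth $\beta\ge0$ with $\beta=0$ on $[-\frac12,\frac12]$ and $\beta=2$ outside $(-\frac34,\frac34)$. Let $\chi$ be a cutoff equal to $1$ on $\{1\le|x|\le6,\ |t|\le\frac34\tau\}$ and supported in $\{\frac12<|x|<7,\ |t|<\tau\}$. For $g=\chi e^{-\lambda\beta(t/\tau)}w$, we have on the support of $\chi$
$$|Hg|\le CK(\lambda|g|+|\nabla g|)+CKe^{-\lambda\beta}(|w|+|\nabla w|)1_{\{\chi\ne1\}} .$$
The first term is absorbed in (4.2) when $\lambda\ge CK^2$.

Where $|x|\ge6$ or $|t|\ge\frac34\tau$, we have $|x|^{-1}-\beta\le\frac16$. Where $|x|\le1$, (2.4) gives $|w|+|\nabla w|\le CKe^{-\Lambda/2}$. Therefore
$$e^{2\lambda/3}\iint_{1\le|x|\le3,\ |t|\le\tau/2}|w|^2\le CK^4\big(e^{\lambda/3}+e^{4\lambda-\Lambda}\big).$$
Take $\lambda=\Lambda/4$, add the assumed bound on $B_1$, and apply (2.5). ∎

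The second lemma is quantitative backward uniqueness in a half-space. What matters is that the threshold for $\Lambda$ is polynomial in $1/\tau$.

**Lemma 8.** *Let $K\ge1$, $0<\tau\le\frac1{100}$ and $\frac12\le T\le1$. Let $w$ be smooth, with bounded derivatives, on $\{x_1\ge-2\}\times[\tau,T]$. Suppose*
$$|Hw|\le K\big(t^{-1/2}|\nabla w|+t^{-1}|w|\big),\qquad|w|+|\nabla w|+|w_t|\le K\tau^{-2}.$$
*If $\Lambda\ge\tau^{-C(d,K)}$ and $|w(\cdot,T)|\le e^{-\Lambda^3}$ on $\{x_1\ge-2\}$, then*
$$|w|\le e^{-\Lambda}\quad\text{on }B(3e_1,1)\times[10\tau,T].$$

*Proof.* Constants in this proof may depend on $K$.

*Step 1: the Appell transform.* Define $W$ by
$$w(x,t)=G\,W(y,s),\qquad G=(2-t)^{-d/2}e^{\frac{|x|^2}{4(2-t)}},\qquad y=\frac x{2-t},\qquad s=\frac t{2(2-t)} .$$
Then $Hw=G(2-t)^{-2}(\partial_s-\Delta_y)W$ and $t/4\le s\le t/2$. Let $[s_0,s_1]$ be the image of $[\tau,T]$. On $\{y_1\ge-1\}\times[s_0,s_1]$ we have
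$$|W|+|\nabla W|\le C\tau^{-2}e^{-|y|^2/8},\qquad|W(y,s_1)|\le Ce^{-\Lambda^3-|y|^2/4},$$
$$|HW|\le C\big(s^{-1/2}|\nabla W|+s^{-1/2}|y||W|+s^{-1}|W|\big).$$

*Step 2: a linear weight.* Let $\chi(y_1)$ vanish for $y_1\le-\frac12$ and equal $1$ for $y_1\ge0$. For $\lambda\ge1$ and $\mu\ge2$, put
$$b(s)=s^\mu-s_0^\mu,\qquad\phi=\lambda b(s)y_1,\qquad v=e^\phi\chi W .$$
In (4.1) we have $D^2\phi=0$ and
$$V=\lambda b'y_1+\lambda^2b^2,\qquad\Theta:=V_s+2\nabla\phi\cdot\nabla V=\lambda b''y_1+4\lambda^2bb'.$$
Since $b'\ge\mu b/s$ and $b''=(\mu-1)b'/s$,
$$\Theta\ge(\mu-1)V/s\qquad\text{for }y_1\ge0. \tag{4.3}$$

Because $\phi\le0$ on the support of $\nabla\chi$,
$$e^{2\phi}|H(\chi W)|^2\le\frac Cs\Big(|\nabla v|^2+\big(\lambda^2b^2+|y|^2+s^{-1}\big)|v|^2\Big)+C\tau^{-6}e^{-|y|^2/4}.$$
The identity $\int|\nabla v|^2=\int(V|v|^2+v\cdot Sv)$ gives
$$\frac Cs\int|\nabla v|^2\le\int|Sv|^2+\frac{C'}s\int\big(|V|+s^{-1}\big)|v|^2.$$
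Insert both bounds in (4.1) and integrate in $s$. We obtain
$$\iint\Theta|v|^2\le C\iint\frac{|V|+\lambda^2b^2+|y|^2+s^{-1}}s\,|v|^2+C\tau^{-6}+\mathcal B, \tag{4.4}$$
where $C$ is independent of $\mu$ and $\lambda$, and
$$\mathcal B=\int\big(|\nabla v|^2+|V||v|^2\big)\Big|_{s=s_0}+\int|V||v|^2\Big|_{s=s_1}.$$

*Step 3: absorption.* Let $\Omega=\{\phi\ge1,\ |y|\le16\lambda b\}$. On $\Omega$ we have $y_1>0$, and
$$V\ge\lambda^2b^2\ge|y|^2/256,\qquad V\ge\mu\phi/s\ge1/s.$$
So on $\Omega$ the coefficient of $|v|^2$ on the right of (4.4) is at most $C''V/s$, with $C''$ independent of $\mu$. Fix $\mu=C''+2$. By (4.3), $\Theta$ exceeds that coefficient on $\Omega$ by at least $V/s\ge1$.

Off $\Omega$ we have $\phi\le1+|y|^2/16$, hence $|v|\le C\tau^{-2}e^{-|y|^2/16}$. Also $|V|+|\Theta|\le C\lambda^2(1+|y|)$. So all integrals over the complement of $\Omega$ are bounded in absolute value by $C\lambda^2\tau^{-6}$.

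Finally, $\phi(\cdot,s_0)=0$, so $\mathcal B\le C\lambda\tau^{-4}+e^{C\lambda^2-2\Lambda^3}$. Altogether,
$$\iint|v|^2\le C\lambda^2\tau^{-6}+e^{C\lambda^2-2\Lambda^3}.$$

Take $\lambda=\Lambda^{5/4}$, so that the last term is at most $1$. On $B(3e_1,1)\times[10\tau,T]$ we have $y_1\ge1$, $b\ge(\tau/4)^\mu$ and $G\le C$. The integral of $|w|^2$ over this cylinder is therefore at most
$$C\Lambda^{5/2}\tau^{-6}\exp\big(-2\Lambda^{5/4}(\tau/4)^\mu\big).$$
For $\Lambda\ge\tau^{-C}$ with $C$ large, (2.5) gives the conclusion. ∎

## 5. Vorticity reaches a prescribed ball

**Proposition 9.** *Let $a\ge1$. Suppose $\mathcal T\subset[0,1]$ has measure at least $A^{-a}$, and $m(0,s,1)\ge A^{-a}$ for all $s\in\mathcal T$. Then for some $s\in\mathcal T$,*
$$\sup_{B(3e_1,1)\times[s-A^{-a},s]}|\omega|>\exp\big(-\Phi^{C(d,a)}\big).$$

*Proof.* Constants may depend on $a$. By Lemma 5 there is $R$ with $4\le R\le A^C$ such that, for each $s\in\mathcal T$, some $y_s\in B_R$ satisfies $|\omega(y_s,s)|\ge1/R$.

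Given $s$ and $\rho\le1$, let $Z$ be a maximal $\rho$-separated subset of $\{x:(x,s,\rho)\text{ is bad}\}$. By Lemma 4, $\#Z\le M$. By Lemma 3(b),
$$|\nabla^ku(x,t)|\le C_k\rho^{-1-k}\qquad\text{if }\operatorname{dist}(x,Z)>\rho,\quad s-\rho^2/64\le t\le s. \tag{5.1}$$
Define the 1-Lipschitz function
$$D(x)=\min\{\operatorname{dist}(x,Z),\,1+|x|\}.$$
The *cost* of a path is its quasihyperbolic length $\int|dx|/D$. By comparing volumes, there is $\xi_0\in B(3e_1,\frac12)$ with $D(\xi_0)\ge1/(4M)$.

**Claim.** *There are $N\le C\log\Phi$ and $\rho_0\ge\Phi^{-C}$ with the following property. For every $\rho\le\rho_0$ there are $s\in\mathcal T$ and a path of cost at most $N$ from $\xi_0$ to a point $y$ with $|\omega(y,s)|\ge1/R$.*

If $Z\cap B_{3R}=\emptyset$, then $D=1+|x|$ on $B_R$, and the segment from $\xi_0$ to $y_s$ costs at most $C\log R$. When $d=3$, Lemma 6(a) provides such a time $s\in\mathcal T$ whenever $\rho\le A^{-C}$. This proves the claim for $d=3$.

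Now let $d\ge4$. Put
$$k_0=\lfloor\log_2M\rfloor,\qquad\gamma=\frac{A^{-a}}{2(k_0+1)}.$$
Take $\eta$ from Lemma 6(b), and then $\sigma$ from Lemma 5. Set
$$\kappa=\min\Big\{\frac{\sigma^2}{10},\frac1{4M}\Big\},\qquad r_k=\kappa^{k+1},\qquad\rho_0=\eta\sigma r_{k_0}.$$
Then $\eta,\sigma,\kappa\ge A^{-C}$ and $\rho_0\ge\Phi^{-C}$.

Apply Lemma 6(b) at the scales $\sigma r_k$, $0\le k\le k_0$, and choose $s\in\mathcal T$ outside all the exceptional sets. By Lemma 5, for each $z\in Z$ and each $k\le k_0$ there is $y$ with
$$\sigma^2r_k\le|y-z|\le r_k,\qquad|\omega(y,s)|\ge1. \tag{5.2}$$

We may assume that $Z$ meets $B_{3R}$. Say that a path from $\xi_0$ is *at stage $k$* if its endpoint $x$ satisfies, for some $z\in Z$,
$$D(x)=|x-z|=r_k,\qquad\#\big(Z\cap B(z,2r_k)\big)\le2^{-k}M.$$
When we move straight towards a nearest point of $Z$, that point remains nearest. Doing this from $\xi_0$, we reach stage $0$ at cost at most $C\log(R/r_0)\le C\log A$.

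Suppose we are at stage $k\le k_0$. Take $y$ from (5.2), and put $\varrho=|y-z|$. Move towards $z$ until the distance to $z$ is $\varrho$. Then follow a shortest arc towards $y$ on the sphere $\partial B(z,\varrho)$. If $D>\varrho/4$ along the whole arc, the arc costs at most $4\pi$ and we have reached $y$.

Otherwise, stop at the first point $x'$ of the arc with $D(x')=\varrho/4$, and let $z'\in Z$ be nearest to $x'$. Then
$$\tfrac34\varrho\le|z-z'|\le\tfrac54\varrho,\qquad r_{k+1}\le\varrho/10.$$
So $B(z,2r_{k+1})$ and $B(z',2r_{k+1})$ are disjoint subsets of $B(z,2r_k)$. One of them contains at most $2^{-k-1}M$ points of $Z$.

If it is the second ball, continue from $x'$ straight towards $z'$. If it is the first, discard the detour and go from $x$ straight towards $z$. In either case we reach stage $k+1$, at additional cost at most $2\log(1/\kappa)+4\pi$.

Stage $k_0+1$ is impossible, since $2^{-k_0-1}M<1$ and the ball contains its centre. So the process reaches a point $y$ as in (5.2), at total cost at most $C(\log A)^2=C\log\Phi$. This proves the claim.

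**Propagation along the path.** On the path, $e^{-N}/(4M)\le D\le5e^N$. Since $N$ does not depend on $\rho$, we can fix $\rho=\Phi^{-C}$ so that
$$\rho\le\min\{\rho_0,\ A^{-a},\ c/R,\ 2^{-21N-1}\},\qquad 20\rho\le D\le1/\rho\ \text{ on the path}.$$

Choose successive points $\xi_0,\dots,\xi_n=y$ on the path, at arclength steps $a_i=D(\xi_i)/20$, the last step possibly shorter. Each full step costs at least $1/21$, so $n\le21N+1$. Moreover $B(\xi_{i+1},a_{i+1})\subset B(\xi_i,3a_i)$, and (5.1) holds on $B(\xi_i,7a_i)$.

Put $s'=s-\rho^5$ and $J_i=[s'-2^{-i}\rho^5,\,s'+2^{-i}\rho^5]$. By (2.2) and (5.1), the function $\omega(\xi_i+a_ix,\,s'+a_i^2t)$ satisfies the differential inequality and derivative bounds of Lemma 7, with
$$K=\rho^{-8},\qquad\tau=2^{-i}\rho^5a_i^{-2}\in[\rho^8,1].$$

Let $\Lambda=\theta^{-n}K^C$ with $C$ large, so that $\Lambda\le\Phi^{C'}$. Suppose $|\omega|\le e^{-\Lambda}$ on $B(\xi_0,a_0)\times J_0$. By Lemma 7 and induction,
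$$|\omega|\le e^{-\theta^i\Lambda}\quad\text{on }B(\xi_i,a_i)\times J_i\qquad(0\le i\le n).$$
In particular $|\omega(y,s')|\le\rho$. Since $|\partial_t\omega(y,\cdot)|\le C\rho^{-4}$ on $[s',s]$, we get $|\omega(y,s)|\le C\rho<1/R$, a contradiction.

As $B(\xi_0,a_0)\times J_0\subset B(3e_1,1)\times[s-A^{-a},s]$, the proposition follows. ∎

## 6. The extreme-point argument

**Proposition 10.** *There are $C_\sharp=C_\sharp(d)$ and $\beta=\exp(-\Phi^C)\le1/3$ such that*
$$\|u(1)\|_\infty\ge A^{C_\sharp}\quad\Longrightarrow\quad\big|\{|u(1)|>\beta\}\big|\ge\beta^d.$$

*Proof.* Put $\tau=1/(100M)$ and $t_j=j/(2M)$ for $0\le j\le M$. Define
$$\Sigma_j=\{x:\ (x,t,r)\text{ is bad for some }t,r\text{ with }r^2\ge\tau,\ [t-r^2,t]\subset[t_j,1]\}.$$
These sets decrease with $j$. If $C_\sharp$ is large, Lemma 3(b) shows that $(x,1,\sqrt\tau)$ is bad for some $x$. So $\Sigma_M\ne\emptyset$.

By Lemma 4, $M$ unit balls cover $\Sigma_0$. Hence the $M+1$ nonincreasing numbers
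$$X_j=\sup\{x_1:x\in\Sigma_j\}$$
lie in a union of $M$ closed intervals of length $2$. Two of them lie in the same interval, so $X_j-X_{j+1}\le2$ for some $j<M$.

Choose $x^*\in\Sigma_{j+1}$ with $x_1^*>X_{j+1}-1$. Translate in space so that $X_j=-3$ and $x^*$ lies on the first coordinate axis. Then $|x^*|\le6$.

*A regular half-space.* If $x_1>-3$ and $t_j+\tau\le t\le1$, then $(x,t,\sqrt{t-t_j})$ is not bad. By Lemma 3(b),
$$|\nabla^ku(x,t)|\le C_k(t-t_j)^{-(1+k)/2}. \tag{6.1}$$
By (2.2), $w(x,t)=\omega(x,t_j+t)$ satisfies the differential inequality and derivative bounds of Lemma 8, with $T=1-t_j$ and with $K$ depending only on $d$.

*Concentration next to it.* Some $(x^*,t,r)$ is bad, with $r^2\ge\tau$ and $[t-r^2,t]\subset[t_{j+1},1]$. Since $m\le CA^2$, we have $m(x^*,s,r)\ge\varepsilon/2$ on a set $\mathcal T\subset[t_{j+1},1]$ of measure at least $c\varepsilon\tau A^{-2}$.

By (2.3), Proposition 9 applies with some $a=a(d)$, which we take so large that $A^{-a}\le\tau$. Since $t_{j+1}=t_j+50\tau$, it gives
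$$\sup_{B(3e_1,1)\times[t_j+10\tau,1]}|\omega|>e^{-\Lambda},\qquad\Lambda=\Phi^C.$$

*Transfer to the final time.* Enlarge $C$ so that $\Lambda$ exceeds the threshold of Lemma 8. That lemma then yields a point $\bar x$ with $\bar x_1\ge-2$ and
$$|\omega(\bar x,1)|>\delta:=e^{-\Lambda^3}.$$
By (6.1), $\|u(1)\|_{C^2(B(\bar x,3/4))}\le C$. By (2.4), $|u(1)|\ge c\delta^2$ at some point of $B(\bar x,\frac12)$. The gradient bound then gives $|u(1)|>c'\delta^2$ on a ball of radius $c'\delta^2$. This proves the proposition. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Given $h\ge T^{-1/2}$, put $R=\beta/h$. Then $5R^2\le T$, so
$$\tilde u(x,t)=R\,u\big(Rx,\,T+R^2(t-1)\big)$$
is classical on $[-4,1]$, with the same bound $A$.

If $h\le\beta A^{-C_\sharp}\|u(T)\|_\infty$, Proposition 10 applies to $\tilde u$ and gives
$$\big|\{|u(T)|>h\}\big|\ge R^d\beta^d=\beta^{2d}h^{-d}.$$
This is (1.1) for any $E\ge\max(\beta^{-2},A^{C_\sharp}/\beta)$.

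If the range of $h$ in (1.1) is empty, (1.2) is immediate. Otherwise, raise (1.1) to the power $q$ and integrate against $dh/h$:
$$\|u(T)\|_{d,q}^q\ge E^{-q}\log\frac{T^{1/2}\|u(T)\|_\infty}E. \tag{7.1}$$
This is (1.2). ∎

For the remaining statements we use the classical local theory of Leray, Kato [K] and Giga [G], and Prodi–Serrin uniqueness:

* Divergence-free data $u_0\in L^d$ generate a maximal mild solution in $C([0,T_*);L^d)$. It is classical on compact subintervals of $(0,T_*)$, and belongs to $L^{d+2}(\mathbb R^d\times(0,T'))$ for every $T'<T_*$.
* If $T_*<\infty$, then
$$\|u(t)\|_\infty\ge c(T_*-t)^{-1/2}. \tag{7.2}$$
* If also $u_0\in L^2$, every Leray–Hopf solution with data $u_0$ agrees with the mild solution while both exist.

**Proof of Theorem B.** By weak continuity, $u(0)\in L^2\cap L^d$. So $u$ is the mild solution for $t<\min(T,T_*)$. Apply (1.2) with $q=d$ on $[t',t]$ and let $t'\downarrow0$. This gives
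$$t^{1/2}\|u(t)\|_\infty\le E\exp\big((EA)^d\big)\le\exp\exp(\Phi^C).$$
By (7.2), a finite $T_*\le T$ is impossible. Smoothness and uniqueness follow. ∎

**Proof of Corollary C.** Let $A(t)=3+\sup_{T_*/2\le s\le t}\|u(s)\|_d$. Apply (1.2) on $[T_*/2,t]$ and use (7.2). For $t$ near $T_*$ this gives
$$\Phi(A(t))^C\ge\tfrac12\log\log\frac1{T_*-t}.$$
Hence, for some $c=c(d)>0$ and all $t$ near $T_*$,
$$A(t)\ge\Big(\log\log\frac1{T_*-t}\Big)^{2c}\quad(d=3),\qquad A(t)\ge\exp\Big(2c\sqrt{\log\log\log\tfrac1{T_*-t}}\Big)\quad(d\ge4).$$
The denominators in Corollary C increase to infinity. If the corresponding upper limit were finite, $A(t)$ would be at most a constant times that denominator, contradicting these bounds.

Under the weak-$L^d$ bound, (7.1) with $q=d$ and (7.2) give
$$\|u(t)\|_d^d\ge dE^{-d}\log\frac{c\,(t-T_*/2)^{1/2}}{E\,(T_*-t)^{1/2}}\ge E^{-d}\log\frac1{T_*-t}$$
for $t$ near $T_*$, because $d/2>1$. ∎
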